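# Singular automorphic products on O(l,2) for l ≥ 7

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1995 Borcherds asked for the holomorphic automorphic products of singular weight on $\mathrm O(l,2)$. We classify them for all $l\ge7$, with no condition on the lattice or the arithmetic group. There are exactly 24. Seventeen are twisted denominators of the fake monster algebra, and seven are not. We construct the additional products from root systems modulo 2 and 4 and from bent functions.

## 1. Introduction

The Macdonald identities exhibit the denominators of affine Lie algebras as Jacobi forms of least possible weight. Their hyperbolic counterpart appeared with Borcherds' fake monster algebra, whose denominator is a modular form of weight 12 on $\mathrm O(26,2)$ [Bor95]. Twisting it by an element $g$ of the Conway group $\mathrm{Co}_0$ gives a denominator $\Phi_g$ [Bor92], which is again an automorphic product of singular weight [Sch06, WW22]. Borcherds asked for all forms of this kind [Bor95, §17, Problem 3], [Bor98, Problem 16.2].

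The existing classifications restrict the lattice. Scheithauer [Sch06, Sch17] and Dittmann [Dit19] treated prime and squarefree level. On lattices $2U\oplus L$, the work of Driscoll-Spittler, Scheithauer and Wilhelm [DSW23] and of Sun, Wang and Williams [SWW23, SWW26] led to a complete list of 27 products, of which 14 have $l\ge7$. For arbitrary lattices, Wang and Williams [WW23] settled $l\ge21$, and Li and Wang [LW26] proved finiteness. Here we give the complete list for $l\ge7$.

### 1.1. Singular products

Let $V$ be a rational quadratic space of signature $(l,2)$, and put $k=l/2-1$. A *singular product* is a nonzero holomorphic modular form of weight $k$ whose divisor is a union of rational hyperplanes $r^\perp$. Any arithmetic subgroup of $\mathrm O(V)$ and any multiplier of finite order are allowed. This includes every holomorphic Borcherds product of singular weight.

Two singular products are *equivalent* if a rational similitude matches their hyperplanes. They then agree up to a change of variables, a constant and possibly complex conjugation.

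### 1.2. Main results

We will see that the nonzero restrictions of a singular product to the one-dimensional cusps are $\mathrm{GL}_2^+(\mathbb Q)$-translates of an eta quotient $\prod\eta(j\tau)^{b_j}$. We call $\prod j^{b_j}$ its *type*.

**Theorem 1.1.** *Up to equivalence there are exactly 24 singular products with $l\ge7$. They are distributed as follows. Each of the 17 types contains exactly one twisted denominator of the fake monster algebra.*

| $l$ | types with one product | types with several products |
|---|---|---|
| 26 | $1^{24}$ | |
| 18 | $1^82^8$ | |
| 14 | $1^63^6,\ 2^{12}$ | |
| 12 | $1^42^24^4$ | |
| 10 | $1^45^4,\ 1^22^23^26^2,\ 1^{-8}2^{16},\ 3^8$ | $2^44^4$ (two) |
| 8 | $1^37^3,\ 1^22^14^18^2,\ 1^{-3}3^9,\ 1^{-4}2^64^4,\ 1^{-4}2^53^46^1$ | $2^36^3$ (two), $4^6$ (six) |

Thus Conway's group accounts for every singular product when $l\ge11$, and misses seven when $l=8$ or $10$. The divisors of the ten products in the last column are given in Theorems 6.2, 7.1 and 8.4. A power of each is a product of Borcherds lifts. The theorem also proves, for $l\ge7$, the conjecture of [SWW26] on the possible values of $l$.

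### 1.3. Outline of the proof

We start from a one-dimensional cusp where the product does not vanish, as in [WW22]. The reflection principle of [WW23] forces the boundary value to have only simple zeros, which leaves 17 types. For eleven types, an uncertainty principle shows that the type determines the product.

For the other six, the problem is concentrated at one prime $p\in\{2,3\}$. The valence formula shows that the roots are defined modulo 2, 3 or 4; compare its use to bound levels in [Sch17, Dit19, DSW23]. Poisson summation then gives linear equations for the set of roots, which we solve by finite geometry. No machine computation is used.

### 1.4. Outline of the paper

Section 2 collects the tools and Section 3 finds the types. Section 4 treats the eleven tame types, and Sections 5–8 the six wild ones. Section 9 completes the proof.

## 2. Preliminaries

We write $Q(x)=(x,x)/2$, $\mathbf e(t)=e^{2\pi it}$, $L'$ for the dual lattice and $\sigma_r$ for the reflection in $r$. For isotropic $e$ and $x\perp e$, the Eichler transformation is denoted $E(e,x)$. The Fourier transform $\hat\mu$ on a finite group is not normalized. Throughout, $l\ge7$.

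### 2.1. Roots

A *root* of a singular product $F$ is a vector $r$ such that $F$ vanishes on $r^\perp$. By [WW23], the zeros are simple, $F\circ\sigma_r=-F$, and the group $W$ generated by the $\sigma_r$ preserves a lattice. The trace of $\sigma_r\sigma_{r'}$ gives

$$(r,r')^2\in Q(r)Q(r')\,\mathbb Z.\tag{2.1}$$

By Koecher's principle, two singular products on $V$ are proportional if the roots of one are roots of the other.

The congruence subgroup property [Kne79] shows that the set of roots is defined by congruence conditions. We pass freely to its adelic closure, and back by strong approximation. If a unipotent element preserves this closure, so does each of its $p$-adic components.

### 2.2. Expansions at a one-dimensional cusp

Let $J=\langle e_1,e_2\rangle$ be an isotropic plane, with dual isotropic vectors $e_1^*,e_2^*$ and definite complement $V_0$ of dimension $2k$. We use the coordinates

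$$Z=e_1^*+\tau e_2^*+z-\omega e_2+(\tau\omega-Q(z))e_1 .$$

The lines of $J$ are the cusps of the variable $\tau$; the lines $e_1,e_2$ give $\infty,0$. Every vector not orthogonal to $J$ is orthogonal to exactly one line of $J$, and we say that it lies at that cusp. At $\infty$ and $0$ we normalize such vectors as

$$r=-e_2^*+x+(Q(x)-\varrho)e_2+\theta e_1,\qquad r'=e_1^*+x'-(Q(x')-\varrho')e_1+\theta'e_2 .$$

Then $(r,r')=(x,x')+\theta-\theta'$. We call $x\in V_0$ the *centre* and $\varrho$ the *radius*. At any cusp, $\varrho(r)=Q(r)/\gcd((r,e_1),(r,e_2))^2$.

A divisor $\mu$ supported on rational hyperplanes is *principal* if it is a linear combination of divisors of meromorphic modular forms with such support. Weight is a linear function of principal divisors. If $\mu$ takes values in $\{0,1\}$ and has weight $k$, extracting a root gives a singular product with divisor $\mu$.

**Lemma 2.1.** *Let $\mu$ be principal and $m>0$ rational. There is a weakly holomorphic Jacobi form $\varphi_m$ of weight $0$ and index $mQ$ whose singular terms at each cusp are*

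$$m^{-1}\langle\mu(r)\mathbf e(m\theta)\rangle\;q^{m(Q(x)-\varrho)}\,\mathbf e(m(x,z)),$$

*where $\langle\ \rangle$ is the sum over $\theta$ per unit length. If $\varphi_m\ne0$ and its singular terms at the cusp $e$ have radius at most $\varrho(e)$, then*

$$m\cdot\operatorname{mean}_e\varrho(e)\ge k/12 .\tag{2.2}$$

*Proof.* Let $\mu=\operatorname{div}G$. For large $\operatorname{Im}\omega$, define $\varphi_m$ by $\partial_\omega\log G=2\pi i\,(C-\sum m\varphi_m\mathbf e(m\omega))$.

Deep in the tube domain of $e_1$, only hyperplanes with $r\perp e_1$ occur. They cut the cone into chambers. Over each chamber, $\log G$ is a linear function plus a Fourier series. Crossing a wall changes only the exponents normal to it, by re-expanding the factors $1-\mathbf e(\cdots)$ that vanish there. Growing terms cannot occur, by Koecher's argument. Hence the exponents of positive norm come exactly from the logarithms of these factors, which gives the singular terms.

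Inequality (2.2) is the valence formula for a nonzero theta component of $\varphi_m$, which has weight $-k$. ∎

A holomorphic Jacobi form of weight $k$ and index $Q$ is a theta series $\sum c(x)q^{Q(x)}\mathbf e((x,z))$ with periodic $c$. By Poisson summation, its coefficient at the cusp $0$ is, up to the factor $(\tau/i)^{-k}$,

$$c'(x')=\text{the sum of }c(x)\mathbf e((x,x'))\text{ per unit volume of }V_0.\tag{2.3}$$

### 2.3. Some principal divisors

By [WW22], $\Phi_g$ is a singular product. Its sum side shows that the eta quotient of the Frame shape of $g$ is one of its boundary values. We also use the following forms. The first three are the products attached to $A_{1,2}^8$, $A_{2,3}^3$ and $A_{1,2}^3A_{3,4}$ in [SWW23, Chapter 7]. Put $I=2U\oplus\mathbb Z^6$, with standard basis $\epsilon_1,\dots,\epsilon_6$ of $\mathbb Z^6$.

- $\Psi_1$ has weight 4. Its roots are the vectors with $Q=1/2$ in the dual of $U\oplus U(2)\oplus E_8$.
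- $\Psi_2$ has weight 3. Its roots are the vectors with $Q=1/3$ in the dual of $2U\oplus3A_2$.
- $\Psi_3$ has weight 3. Let $T\subset I/2I$ consist of the three classes $\epsilon_i+\epsilon_j$ with $4\le i<j\le6$. Its roots are the $r\in I$ with $Q=1$ and class in $T$, and the $v\in I$ with $Q=1/2$ that pair evenly with $T$.
- $\Psi_4$, a quasi-pullback of $\Psi_1$, has weight 6. Its roots are all $v\in I$ with $Q=1/2$.

**Lemma 2.2.** *Let $(n,f)$ be $(1,\eta^6)$, $(2,\eta(\tau)^4\eta(2\tau)^4)$ or $(3,\eta(\tau)^3\eta(3\tau)^3)$. Let $k$ be the weight of $f=q^a+\cdots$, and let $M$ be even of signature $(2k+2,2)$. Let $\Phi$ be an even function on $M'/M$ supported on $Q\equiv a\bmod1$, whose unitary Fourier transform $\tilde\Phi$ is supported on $nQ\equiv a\bmod1$. If $n=1$, assume $\tilde\Phi=\Phi$.*

*Then the following divisor is principal: it is $\Phi$ on the vectors with $Q=a$ and, if $n>1$, it is $n^{1+k/2}\tilde\Phi$ on those with $Q=a/n$.*

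*Proof.* The group $\Gamma_0(n)$ is generated by $-1$ and two parabolic elements. The support conditions say that $\Phi/f$ transforms under these by the Weil representation. Its trace to $\mathrm{SL}_2(\mathbb Z)$ has the stated principal part. Apply [Bor98, Theorem 13.3]. ∎

## 3. Eta quotients associated with singular products

Write $F=f(\tau)+\sum_{m>0}\psi_m(\tau,z)\mathbf e(m\omega)$. Every $\psi_m$ is a theta series. We call $J$ a *Leech plane* if $f\ne0$. The Fourier coefficients of $F$ are supported on isotropic vectors, so every isotropic line lies in a Leech plane.

Fix a Leech plane. No root is orthogonal to $J$, since its reflection would give $f=-f$. By Hurwitz's theorem, $f$ then has no zeros in the upper half-plane. Let $a(e)$ be its order in $q$ at the cusp $e$.

The roots with given centre and radius are permuted by their own reflections. So their values of $\theta$ form a coset of $m^{-1}\mathbb Z$ for some $m$, which we call their *level*. Rescale $Q$ so that $\psi_1$ is the first nonzero $\psi_m$.

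**Proposition 3.1.**

1. *A root at $e$ has $m\ge1$ and $m\varrho\le a(e)$.*
2. *Suppose $a(e)>0$. Then there are roots at $e$ with $m=1$ and $\varrho=a(e)$, called* leading roots*, and $f$ is a power series in $q^{a(e)}$. The theta series $f\varphi_1$ is supported on their centres. Its coefficients are $\mathbf e(\theta)$ times the leading coefficient of $f$.*
3. *If a root with centre $x$ has $m\varrho=a(e)$, and $x_0$ is the centre of a leading root at $e$, then $Q(x-x_0)\in\varrho+a(e)\mathbb Z$ and $Q(x-x_0)\ne\varrho$.*

*Proof.* We have $\varphi_1=-\psi_1/f$, and $\varphi_m=0$ for $m<1$. So all levels are at least 1, by Lemma 2.1.

The product of two neighbouring parallel reflections is the translation by $r/(m\varrho)$. It fixes $F$, so $f$ is a power series in $q^{m\varrho}$. Its constant term vanishes by anti-invariance. This proves (1). Part (2) follows from Lemma 2.1, because $\psi_1$ is nonzero at every cusp.

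The same translation preserves the leading roots $r_0$. Hence $(r_0,r)=a(e)+\varrho-Q(x-x_0)$ lies in $a(e)\mathbb Z$. If $Q(x-x_0)=\varrho$, then $\sigma_{r_0}r=r-r_0$ is orthogonal to $J$, which is impossible. ∎

Suppose that $f=q^a+\cdots$ vanishes at $\infty$ and $0$. Let $\lambda$ be the leading coefficient of $(\tau/i)^kf$ at $0$; for an eta quotient, $\lambda=\prod j^{-b_j/2}$. By (2.3), every leading root $r'$ at $0$ satisfies

$$\sum_{r\text{ leading at }\infty}\mathbf e((r,r'))=\lambda\quad\text{per unit volume of centres}.\tag{3.1}$$

**Proposition 3.2.** *The integer $l$ is even.*

*Proof.* Suppose $2k$ is odd, and fix a cusp $e$ of $J$. An element of the modular group fixing $e$ moves the ray $J/e$ to another isotropic ray. Choose coordinates in which that ray has centre $0$. Then the coefficients of $f$ reappear, up to roots of unity, as the constant terms of the $\psi_m$, with $m$ proportional to the exponent.

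All $\psi_m$ have the same multiplier on a fixed group $\Gamma(N)$. Suppose $\psi_m$ and $\psi_{m'}$ have nonzero constant terms. A matrix sufficiently congruent to $\operatorname{diag}(d^{-1},d)$ multiplies their ratio by $\left(\frac{mm'}d\right)^{2k}$. This must be 1 for $d\equiv1\bmod N$.

So the exponents of $f$ lie in finitely many square classes, at every cusp. The same then holds for each Nebentypus component of $f$. Note that $f$ has a theta multiplier, since $\psi_1$ does. By Vignéras [Vig77], a nonzero form of half-integral weight with such support has weight $1/2$ or $3/2$. But $k\ge5/2$. ∎

**Proposition 3.3.** *Up to $\mathrm{GL}_2^+(\mathbb Q)$ and scalars, $f$ is one of the 17 eta quotients in Theorem 1.1, or a form of weight 3 on $\Gamma_1(5)$ with simple zeros at three cusps.*

*Proof.* Like $\psi_1$, the form $f$ is invariant under a congruence subgroup. Let $G_p\subset\mathrm{SL}_2(\mathbb Q_p)$ be the compact open group generated by the unipotent elements that fix $f$. At an end vertex of its fixed subtree, some generator is nontrivial modulo $p$. So in a suitable basis, $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)\in G_p\subset\mathrm{SL}_2(\mathbb Z_p)$ for all $p$.

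Put $\Gamma=\mathrm{SL}_2(\mathbb Z)\cap\prod G_p$, and take $N$ maximal with $\Gamma\subset\Gamma_0(N)$. By Proposition 3.1, $a(e)$ is zero or the reciprocal of the width of $e$ in $\Gamma$. The valence formula gives

$$\frac14\le\frac k{12}\le\frac{\#\{\text{cusps of }\Gamma_0(N)\}}{[\mathrm{SL}_2(\mathbb Z):\Gamma_0(N)]}.$$

Hence $N\in\{1,\dots,9,12,16\}$. The orders at the cusps determine $f$. Equality on the right gives, in this order of $N$,

$$1^{24},\ 1^82^8,\ 1^63^6,\ 2^{12},\ 1^45^4,\ 1^22^23^26^2,\ 1^37^3,\ 2^44^4,\ 3^8,\ 2^36^3,\ 4^6 .$$

Suppose the inequality is strict, and measure orders in the local parameters of $\Gamma_0(N)$. By maximality of $N$, some unipotent generator of $G_p$ has lower left entry of the same valuation as $N$.

For squarefree $N$ this gives $\Gamma=\Gamma_1(N)$, with all orders 0 or 1. We obtain $1^{-8}2^{16}$, $1^{-3}3^9$, the form on $\Gamma_1(5)$, and $1^{-4}2^53^46^1$.

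For $N=4,8,9$ the closure of $\Gamma_0(N)/\pm1$ is a pro-$p$ group. It is generated by any choice of parabolic generators at all cusps but one.

For $N=4$ we get $\pm\Gamma=\Gamma_0(4)$, so the orders lie in $\{0,\frac12,1\}$. The triples $(1,\frac12,0)$, $(\frac12,\frac12,\frac12)$, $(1,1,0)$, $(1,\frac12,\frac12)$, $(1,1,\frac12)$ give $1^{-4}2^64^4$, $4^6$, $1^{-8}2^{16}$, $2^44^4$, $1^42^24^4$.

For $N=8,9$ we have $k=3$, and the orders at the four cusps sum to 3. Either they are $(1,1,\frac12,\frac12)$, or order 1 occurs at three cusps. In the second case $\pm\Gamma=\Gamma_0(N)$ and the orders are $(1,1,1,0)$. This gives $4^6$, $1^22^14^18^2$ and $1^{-4}2^64^4$ for $N=8$, and $1^{-3}3^9$ for $N=9$. ∎

## 4. The tame case: eleven rigid types

The types $2^{12}$, $3^8$, $2^36^3$, $2^44^4$, $4^6$ and $1^{-3}3^9$ are called *wild*. The others are *tame*.

**Theorem 4.1.** *The form on $\Gamma_1(5)$ does not occur. Two singular products with Leech planes of the same tame type are equivalent.*

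*Proof.* Represent the three non-cuspidal tame types by $1^82^{-8}4^8$, $1^42^{-6}4^8$ and $1^52^{-4}3^16^4$. On $\Gamma_1(5)$ let $f$ vanish at $\infty$, $2/5$ and $0$. In every case $a(\infty)=1$ and $a(0)=1/n$ for an integer $n\le8$. By inspection, $a(s/d)<d^2/n$ at every cusp with denominator $d>1$.

*The leading roots.* Let $r$ be a root at $\infty$ with $m\varrho=1$, and let $r'$ be leading at $0$. Write $m(r,r')=s/d$ in lowest terms. Then $\sigma_rr'$ lies at the cusp $s/d$ and has radius $d^2/n$. Proposition 3.1 forces

$$m(r,r')\in\mathbb Z.\tag{4.1}$$

Choose coordinates so that $0$ is a leading centre at both cusps, with $\theta=0$ at $\infty$. Let $K$ be spanned by the leading centres at $\infty$. By (4.1), all leading roots at the two cusps have integral $\theta$, and the leading centres at $0$ lie in $K'$. By (2.3) they fill $K'$. Fourier inversion gives $f\varphi_1=\Theta_K$, the theta series of $K$.

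Proposition 3.1(3) shows that $K$ and $K'(n)$ are even and have no vectors with $Q=1$. Put $D=K'/K$, and let $D[d]$ be its $d$-torsion. The nonzero coefficients of $\Theta_K$ at a cusp of denominator $d$ have modulus $(|D[d]|/|D|)^{1/2}$ [Sch09]. Where $f$ vanishes, its leading coefficient must have the same modulus.

On $\Gamma_1(5)$ this is impossible. Let $A=1+\cdots$ and $B=q+\cdots$ be the usual forms of weight one, and let $\gamma$ be the golden ratio. Then $f=AB(A-cB)$ with $c=\gamma^5$ or $-\gamma^{-5}$. The diamond operator exchanges $A$ and $B$ up to sign. So the modulus at $2/5$ is $|c|$ instead of 1.

For the eta quotients we obtain $|D|=\prod j^{b_j}$, and $|D[d]|=\prod\gcd(d,j)^{b_j}$ at the zeros of $f$.

*The lattice $K$.* We use [CS99, Chapters 6 and 15].

- For $n=1$, for $n$ prime and for $1^52^{-4}3^16^4$, the rank, level and determinant fix the genus.
- For $1^22^23^26^2$ there are two genera. Their theta series have opposite constant terms at $1/3$. This changes the product of the leading roots of centre $0$ at $\infty$ and $1/3$ by $3/2$. By (2.1) that product is an integer, so only one genus is possible.
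- For $1^42^24^4$ and $1^22^14^18^2$, the oddity formula and sign walking leave only $2_2^{+2}4_{\mathrm{II}}^{+4}$ and $2_7^{+1}4_7^{+1}8_{\mathrm{II}}^{+2}$.
- For $1^82^{-8}4^8$ we have $\det K=2^8$ and minimum at least 4. So $K=E_8(2)$, the unique densest lattice of rank 8.
- For $1^42^{-6}4^8$ we have $D=D[4]$, of order $2^{10}$. So $K'(4)$ is integral of determinant 4 and minimum at least 2, and is therefore $D_6$.

*Uniqueness.* Consider a root with $m>1$ and $m\varrho=a(e)$. At $\infty$, Proposition 3.1(3) and (4.1) show that $m\mid n$ and that its centre satisfies

$$x\in D[m],\qquad Q(x)\equiv1/m\bmod1.\tag{4.2}$$

The same holds at $0$ for $K'(n)$. For $1^42^{-6}4^8$ we use only Proposition 3.1(3) at $0$.

Let $F_1,F_2$ have the same type. If their lattices are isometric, identify them. Otherwise take an adelic isometry between them. The local orthogonal groups of $K$ realize both determinants and all unit spinor norms, so strong approximation applies. It replaces $F_2$ by an equivalent form with the same leading roots as $F_1$. The conditions (4.2) and $m\varrho\le a(e)$ are preserved.

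Suppose $\varphi_m$ is the first nonzero Jacobi form attached to $F_1/F_2$. Then $m>1$, and the roots of smaller level cancel. So $f\varphi_m$ is a theta series supported on centres of roots of level $m$. Let $n_\infty,n_0$ count the possible classes of centres at the two cusps. The uncertainty principle for the Fourier transform (2.3) gives

$$n_\infty n_0\ge m^{2k}.$$

This fails in every case.

- If $n$ is squarefree or $m=n$, the two $m$-torsion groups have orders with product $m^{2k}$, and $x=0$ is excluded.
- For $1^42^24^4$ and $1^22^14^18^2$ with $1<m<n$, each group has order $2m^k$. Half its elements have $mQ(x)\notin\mathbb Z$, and again $0$ is excluded.
- For $E_8(2)$, every class with $Q\equiv1/2$ contains a vector with $Q=1/2$. So $n_\infty=0$ by Proposition 3.1(3).
- For $K=D_6'(4)$ and $K'(8)=D_6(2)$, the bounds for $(n_\infty,n_0)$ are $(16,2)$ when $m=2$ and $(240,12)$ when $m=4$. The classes at $0$ are represented by $((\pm\frac12)^6)$ and by permutations of $((\pm\frac12)^5,0)$.

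Hence $F_1$ and $F_2$ have the same roots outside $J^\perp$. Every root has a translate outside $J^\perp$ under a common arithmetic group, so all roots agree. ∎

## 5. The wild case: reduction to one prime

Take $f=\eta^{12}$, $\eta^8$, $\eta(\tau)^3\eta(3\tau)^3$, $\eta(\tau)^4\eta(2\tau)^4$ or $\eta^6$. For $1^{-3}3^9$, take the form on $\Gamma(3)$ that vanishes at $\infty,0,1$. Put $N=1/a(\infty)\in\{2,3,4\}$, and let $p$ be the prime dividing $N$.

**Lemma 5.1.** *After multiplying $Q$ by $N$, there is a $W$-invariant even lattice $L$ with the following properties.*

1. *$L$ is unimodular away from $p$, except that for $2^36^3$ it is 3-elementary with two blocks of rank 5. Up to squares, $\det V=3$ for $2^36^3$ and $1^{-3}3^9$, and $\det V=1$ otherwise.*
2. *$L$ is $p$-elementary and has no $W$-invariant even overlattice of $p$-power index. For $4^6$, the form $Q$ takes odd values on $2L'$. Otherwise $pQ$ is integral on $L'\otimes\mathbb Z_p$.*
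3. *The roots are represented by sets $\Delta^0\subset\{r\in L:Q=1\}$ and $\Delta^1\subset\{v\in L':Q=1/p\}$, defined by conditions at $p$ only. For $2^36^3$, each set has a second family, consisting of reflective vectors of three times these norms.*

*At $p$, we may require $L$ to contain a given isotropic lattice that pairs integrally with all roots.*

*Proof.* Before rescaling, normalize as in Section 4. Let $K_\infty,K_0$ be spanned by the leading centres. By (2.1), products of leading roots at the two cusps lie in $N^{-1}\mathbb Z$. By (2.3), the centres at $\infty$ are periodic under $K_0'$, and conversely. So $K_\infty$ and $K_0$ are dual at each prime $\ell\ne p$.

For the cuspidal types, (3.1) shows that $\lambda\operatorname{vol}(K_0')$ is a real element of $\mathbb Z[\mathbf e(1/N)]$, hence an integer. This gives $\det V$. For $2^36^3$, applying it at both cusps shows that $\det K_\infty$ has 3-part 27.

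For $\ell\ne p$ put $L_\ell=\langle e_1,e_2,e_1^*/a(0),e_2^*\rangle\oplus K_\infty\otimes\mathbb Z_\ell$. The leading roots at $\infty$ give all $E(e_1,x)$ with $x\in e_1^\perp\cap L_\ell$. A reflection at $0$ exchanges the lines $e_1$ and $e_1^*$. When $L_\ell$ is unimodular, we thus have all Eichler transformations for a hyperbolic pair.

For $2^36^3$ and $\ell=3$, use $e_2$ instead. The leading roots at $0$ give $E(e_2,x)$ for $x\in U(3)\oplus3K_0$. Two 3-adic leading roots at $\infty$ with $Q(x-x')=a(\infty)$ differ by a root orthogonal to $J$. These roots give $E(e_2,x-x')$, and such differences span $K_\infty\otimes\mathbb Z_3$. The same argument applies to the dual lattice.

It follows that $W$ preserves $L_\ell$. By Eichler's criterion, the roots satisfy no further condition at $\ell$. For $1^{-3}3^9$, even unimodularity at 2 forces $\det V=3$.

At $p$, (2.1) shows that $\Delta^0$, $p\Delta^1$ and the given isotropic lattice span an invariant even lattice. Enlarge it to a maximal one. Its discriminant form has no nonzero isotropic subgroup that is stable under all isometries. For $p=3$ it is therefore elementary.

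For $p=2$ the only other possibility is $\mathbb Z/4\oplus(\mathbb Z/2)^{\mathrm{odd}}$, which $\det V$ excludes. The characteristic element is then zero or has $Q=1/2$. The latter happens exactly when the signed discriminant is $3\bmod4$, that is, for $4^6$. ∎

**Lemma 5.2.** *Within a wild type, $F$ is determined up to equivalence by the isometry class of its $p$-adic set of roots.*

*Proof.* The adelic stabilizer of the roots contains reflections at every prime, and all unit spinor norms away from $p$. For $p=2$ it also contains the spinor norm 5. Indeed, we show below that the roots are defined modulo 4, so we may use $\sigma_r\sigma_{r'}$ with $r'\equiv r\bmod4$ and $Q(r')\equiv5Q(r)\bmod8$. The sign $-1$ is a rational spinor norm. Now apply strong approximation. ∎

From now on we work at $p$. Put $X=L/pL'$ and $Y=L'/L$, with forms $Q$ and $pQ$ modulo $p$. For $4^6$ we regard $X$ as a symplectic space. Multiplying $Q$ by $p$ exchanges $\Delta^0$ and $\Delta^1$; we call this *duality*. Let $\mu$ be the indicator function of the roots.

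An isotropic plane is *pure* if it maps injectively to $X$. It is *mixed* if it has a basis $e,e'$ with $e$ nonzero in $X$ and $e'\in pL'$ primitive in $L$. For $2^36^3$, all planes used below are taken mixed at 3.

**Lemma 5.3.**

1. *If pure planes exist, then $\mu(r)$ depends only on $r\bmod NL$ for $r\in L\setminus pL'$.*
2. *For $2^44^4$, the sets $\Delta^0,\Delta^1$ are defined modulo $2L$ and $2L'$. For $1^{-3}3^9$, if mixed planes exist, $\Delta^1$ is defined modulo $L$.*

*Proof.* The mean of the largest possible radius is 1 on a pure plane, or $1/2$ for $2^36^3$. On a mixed plane it is $2/(p+1)$.

Let $r$ be a root that pairs primitively with $J\cap L$, and let $e$ generate $J\cap L\cap r^\perp$. The level of $r$ is a power of $p$. By (2.2), it is at least $1/N$ on a pure plane. On a mixed plane it is at least $1/2$ for $2^44^4$, and at least 1 for $1^{-3}3^9$. So $r+Ne$, $r+2e$ or $r+e$, respectively, is again a root.

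An even $\mathbb Z_p$-lattice containing $U$ is spanned by the isotropic vectors that lie in a copy of $U$. Apply this to $r^\perp$ in $L$ or in the dual lattice, and use successive approximation. For $2^44^4$ with $\dim X=2$ there are no pure planes, but then $r+2L$ meets the quadric only in $\pm r+4L'$. ∎

Regard $\mu$ as a function modulo $NL$, zero where $Q\not\equiv1\bmod N$. Put $\zeta=\mathbf e(1/N)$.

**Lemma 5.4.** *Let the type be $2^{12}$, $3^8$, $2^36^3$ or $4^6$, and suppose pure planes exist. There is a constant $\kappa>0$ such that*

$$\sum_{r\bmod NL,\ (r,e)\equiv-1}\mu(r)\zeta^{(r,y)}=\kappa\sum_{\theta\bmod N}\mu(y+\theta e)\zeta^\theta\tag{5.1}$$

*whenever $e$ is isotropic, $y\perp e$, and $e,y$ are independent in $X$. For $2^36^3$, the two sides use the two different families.*

*Proof.* Choose a pure plane with $e_2=e$ and $(y,e_1)=1$. By Lemmas 2.1 and 5.3, $f\varphi_{1/N}$ is holomorphic, so it is a theta series. If $Q(y)\equiv1$, then (2.3) gives (5.1) with the left sum restricted to $(r,e_1)\equiv0$. Replacing $e_1$ by $e_1+je_2$ gives the same value for $(r,e_1)\equiv j$.

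Replacing $y$ by $y+se_1$ multiplies the $j$-th part by $\zeta^{js}$. Summing over $j$ proves the formula for all values of $Q(y)$. ∎

**Lemma 5.5.** *Suppose all Leech planes have the same type, one of those in Lemma 5.4. Let $e$ be isotropic, pair integrally with all roots, and pair to a unit with some root of $\Delta^0$. Then $e$ lies in a lattice $J_0$ in a Leech plane such that $J_0$ pairs integrally with all roots. Every $r\in\Delta^0$ that pairs primitively with $J_0$ has level exactly $1/N$ relative to $J_0$.*

*Proof.* Take a Leech plane through $e$. Its leading roots lie all in $\Delta^0$ or all in $\Delta^1$. Scale $J_0$ so that they pair primitively with it. By Proposition 3.1(1), $J_0$ pairs integrally with every root.

If the leading roots were in $\Delta^1$, the same bound would give $(J_0,\Delta^0)\subset p\mathbb Z_p$. A generator of $J_0\cap\mathbb Qe$ would then lie in $p\mathbb Z_pe$, and could not pair to a unit with a leading root. So they lie in $\Delta^0$, and $e$ is primitive in $J_0$. The roots in the last assertion have maximal radius, so they are leading. ∎

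For $p=2$, call two classes in $X$ *adjacent* if they pair nontrivially. A root class is *isolated* if it is adjacent to no root class. Let $r,r'$ be roots over $\xi$, and let $t$ be a root over an adjacent class. Put $t'=\sigma_{r'}\sigma_rt$. Every vector $r''$ over $\xi$ satisfies

$$\sigma_t\sigma_{t'}r''=r''+\alpha r+\alpha'r'+\beta t,\qquad\alpha,\alpha'\text{ odd},\ \beta\text{ even}.\tag{5.2}$$

In Theorems 6.2 and 8.4 we assume that all Leech planes of $F$ have the stated type. This is justified in Section 9.

## 6. The wild case: root systems over $\mathbb F_2$ and $\mathbb F_3$

**Proposition 6.1.** *Let the type be $2^{12}$, $3^8$ or $2^36^3$, and let $X$ have Witt index at least 2. Then each family in $\Delta^0$ is the full preimage of a set $S\subset X$. If $S$ is neither empty nor the whole quadric, then it is one of the following root systems modulo $p$:*

- *for $p=3$: $4A_1$ in dimension 4, or $E_8$ in dimension 8;*
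- *for $p=2$ and $X$ of minus type: $3A_2$ in dimension 6, or $A_{11}$ in dimension 10, with the same $S$ for both families;*
- *for $2^36^3$ and $X$ of plus type: $A_2$ in dimension 4, the two families giving the two copies of $A_2$.*

*Proof.* By the signature, $X$ has minus type for $2^{12}$ and plus type for $3^8$. Put $s=|X|^{1/2}$.

Equation (5.1) says that $\hat\mu-p\kappa\mu$ is unchanged under $y\mapsto y+e$. By Eichler's criterion it depends only on $Q(y)$ when $y\notin pL'$. So $\mu$ descends to $X$. Let $g$ be $\mu$ minus its mean on the quadric. Then $\hat g$ is a positive multiple of $g$, so $\hat g=sg$.

For $2^36^3$, we find instead that $\hat g$ is a positive multiple of the function $g'$ of the other family. Both $g$ and $\hat g$ are supported on $Q=1$, so $g$ is a sign eigenvector of the Weil representation. Thus $\hat g=sg$ for minus type, and $\hat g=-sg$ for plus type. In the first case $g'=g$. In the second the two families are complementary, and each is stable under all reflections. This happens only in dimension 4.

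In the remaining cases, count the triples in $S$ with sum zero. Their number is $s^{-2}\sum\hat\mu^3$. Since $S$ is closed under its reflections, it is also $|S|d$, where $d$ counts the $r'\in S$ with $(r,r')=-1$ for a fixed $r\in S$.

For $p=2$ write $|S|=j(s+1)$. Then $\hat\mu=j$ on nonzero isotropic vectors, and $\hat\mu=s\mu-3j$ on the others. So $2d=js-s+4j$, and the count becomes

$$(s-2j)\big((3-j)s-16j\big)=0 .$$

The first factor gives the whole quadric. Otherwise $(j,s)=(1,8)$ or $(2,32)$. The first pair gives $3A_2$. The second gives a graph with 66 vertices and degree 20, in which non-adjacent vertices have 4 common neighbours.

For $p=3$ write $|S|=j(s-1)$. On nonzero vectors with $Q=0,-1,1$ we have $\hat\mu=-j,\ 2j,\ s\mu-4j$. So $3d=js-s+3j$, and

$$(s-3j)\big((4-j)s-27j\big)=0 .$$

Hence $(j,s)=(1,9)$, $(2,27)$ or $(3,81)$. The first pair gives $4A_1$.

Otherwise $S$ contains a triple $r,r+y,r-y$ with $y$ isotropic. Up to sign, $js/3$ roots are not orthogonal to $y$, and each of them is non-orthogonal to exactly two members of the triple. Every other root is non-orthogonal to none or to all three. If $n_3$ counts the latter, then

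$$3n_3=3(d-3)-2js/3=(j-3)(s/3+3).$$

So $j=3$ and $n_3=0$. The graph on $S/\pm1$ has 120 vertices and degree 56, and non-adjacent vertices have 24 common neighbours.

Both graphs are connected reduced cotriangular spaces. By the theorem of Shult and Hall [Hal89], such a space consists of the transpositions of a symmetric group, the nonzero vectors of a symplectic $\mathbb F_2$-space, or the nonsingular vectors of an orthogonal one. The parameters single out the graphs of $A_{11}$ and $E_8$. So $S$ contains the corresponding Dynkin diagram, whose reflection closure already has $|S|$ elements. ∎

**Theorem 6.2.** *The types $2^{12}$ and $3^8$ contain one product each. The type $2^36^3$ contains two. One is the product attached to $F_{4,6}A_{2,2}$ in [SWW23]. The other vanishes on the reflective vectors with $Q=1$ or $3$ in $2U\oplus E_6'(3)$ whose classes modulo 2 lie in a fixed copy of $A_{11}$.*

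*Proof.* Choose $L$ so that the given Leech plane is pure. Its leading roots show that $S$ is proper and nonempty. By Proposition 6.1, either $Y$ has Witt index at least 2, or the type is $2^36^3$, $S=A_{11}$ and $Y=0$.

In the first case Proposition 6.1 applies to $Y$ by duality. Maximality of $L$ gives $\Delta^1\ne\emptyset$. Suppose a family in $\Delta^1$ filled its quadric. Then the roots would span $L'$. The dual form of Lemma 5.5 would give roots of that family of level $1/p$, whereas they have level 1.

So the pair of root systems is $\{3A_2,A_{11}\}$, $\{4A_1,E_8\}$ or $\{A_2,3A_2\}$. Lemma 5.2 gives uniqueness. These are realized by $\Phi_{2^{12}}$, $\Phi_{3^8}$ and the product for $F_{4,6}A_{2,2}$.

If $Y=0$, then $L=2U\oplus E_6'(3)$. The lift of $\eta(\tau)^3/\eta(3\tau)^9$ vanishes exactly on the vectors with $Q=1$. As $E_6'(3)$ has no such vectors, its weight is 12 by [Gri18, Proposition 2.6]. Since $L'(3)\cong L$, the other family also gives weight 12.

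The set $A_{11}$ contains $66$ of the $528$ nonsingular classes, and $g=1_{A_{11}}-\frac18$ satisfies $\hat g=32g$. Apply Lemma 2.2 with $n=3$ to $2L$ with the form $Q/2$. It shows that $g$, taken on both families, is principal. It has mean zero, so its weight is 0. The required divisor is therefore principal of weight $24/8=3$. ∎

**Theorem 6.3.** *A product with a Leech plane of type $1^{-3}3^9$ is equivalent to $\Psi_2$.*

*Proof.* Make the plane pure, and let $e_0$ be a cusp where $f$ does not vanish. No root is orthogonal to $e_0$.

If $\dim Y\ge3$, Lemma 5.3(2) would let us move any root of $\Delta^1$ into $e_0^\perp$. If $\dim Y=1$, then $L=2U\oplus E_6$, whose dual has no vector with $Q=1/3$. So $\Delta^1=\emptyset$.

By Lemma 5.3(1), we can choose the signs of the roots so that $(r,e_0)\equiv1\bmod3$. Then $(r,r')\not\equiv1$, since otherwise $\sigma_rr'$ is orthogonal to $e_0$ modulo 3. If $(r,r')\equiv2$, then $-r-r'$ is a root modulo 3. This shows that $(r,r')\equiv2$ is an equivalence relation, with different classes orthogonal.

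Let $\pi$ be the proportion of leading roots at $\infty$ that are equivalent to a given leading root at $0$. By (3.1), $\lambda$ is the density of the centres times $1-\pi+\pi\zeta^{\pm1}$, with a fixed sign. We have $|\lambda|=1$ by the symmetry of $f$, and the density is irrational. So $\pi\ne0$, and $\pi$ is determined by $\arg\lambda$.

The same holds for the other pairs of cusps. Hence the number of classes is $1/\pi$ and depends only on $f$. For $\Psi_2$ it is three.

The roots therefore span $3A_1\oplus K(3)$ over $\mathbb Z_3$, with $K$ integral. By Witt's theorem, a maximal integral lattice containing $K$ is the one that occurs for $\Psi_2$. After an equivalence, the roots of $F$ are thus roots of $\Psi_2$. ∎

## 7. The wild case: two products of type $2^44^4$

**Theorem 7.1.** *There are exactly two products with a Leech plane of type $2^44^4$. For one, the root classes form $2A_2+A_1$ in each of two blocks of dimension 6. The other is attached to the bent function in four variables.*

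*Proof.* Both $\Delta^0$ and $\Delta^1$ contain leading roots. The blocks have plus type. Put $s=|X|^{1/2}$ and $t=|Y|^{1/2}$, so that $st=64$. Let $g_0(\xi)$ and $g_1(\upsilon)$ be the proportions of roots over nonsingular classes $\xi\in X$ and $\upsilon\in Y$.

*Linear conditions.* Choose lifts $r_0,v_0$ of $\xi,\upsilon$ with $(r_0,v_0)$ even. Let $d_{\xi,\upsilon}$ be the divisor equal to $(-1)^{(r,v_0)}$ over $\xi$ and to $\frac8s(-1)^{(v,r_0)}$ over $\upsilon$. It is principal of weight 0, by Lemma 2.2 applied to $2L$ with the form $Q/2$.

Decompose $\mu$ under the transformations $E(e,e')$ of mixed planes. A nontrivial component has a character $\xi\otimes\upsilon$, and is supported over $\xi$ and $\upsilon$. If one of its two parts vanishes, then $\varphi_{1/2}$ violates (2.2), so the component is zero. Hence

$$\mu=g_0+g_1+\sum c_{\xi,\upsilon}\,d_{\xi,\upsilon},\tag{7.1}$$

where the sum is over nonsingular classes.

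The lattice $L$ splits $U\oplus U(2)$. By Bruinier's converse theorem [Bru14], the average of $\mu$ over its discriminant kernel comes from a Borcherds lift. The obstructions [Bor99] are $\eta^{12}$ times the sign eigenvectors of the Weil representation. Together with duality, this shows that $g_0+g_1$ is principal exactly when

$$\hat g_0=\tfrac s2\,g_0,\qquad\hat g_1=\tfrac t2\,g_1\quad\text{on nonsingular classes}.\tag{7.2}$$

Put $u_0=\frac2s\sum g_0$ and $u_1=\frac2t\sum g_1$. The form $\Psi_1$ has $t/2$ full classes in $Y$. Comparing averages with it and its dual, we find that the weight is $4(u_0+u_1)$. So $u_0+u_1=1$.

By (7.2), $g_i\le u_i$, with equality at a root class exactly when it is isolated. Parseval's identity applied to (7.1) gives

$$\tfrac1s\sum g_0(1-g_0)=\tfrac1t\sum g_1(1-g_1).$$

Subtracting $u_0u_1/2$ from both sides gives $\frac1s\sum g_0(u_0-g_0)=\frac1t\sum g_1(u_1-g_1)$. So non-isolated classes occur in both blocks or in neither.

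*Some class is not isolated.* By (5.2), the roots over such a class form a coset. By (7.1), the nonzero elements of its annihilator are nonsingular. Since $g_i<u_i<1$, the annihilator is a line or an anisotropic plane, and $g_i=1/2$ or $1/4$. It is stable under the reflections of the other block. So it is an isolated class or a component $A_2$.

Say $u_0\le1/2$. Then the non-isolated classes in $X$ have $g_0=1/4$, and each is paired with a component $A_2$ in $Y$. The annihilator for that component contains a non-isolated class, so it is also a plane. Comparing coefficients in (7.1) gives $s=8$. Then (7.2) gives $u_0=u_1=1/2$.

Each block therefore consists of components $A_2$ with $g_i=1/4$ and isolated classes with $g_i=1/2$. As $\sum g_i=2$, it is $2A_2+A_1$. The components of the two blocks are matched. By (7.1), a vector over a root class is a root exactly when it pairs evenly with the roots of the matched component.

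Split off a unimodular sublattice of rank 6 that contains roots for the three components in $X$. This shows that the system is unique up to isometry. It satisfies (7.1) and (7.2), so it exists.

*All classes are isolated.* Maximality of $L$ forces $\dim Y=2$, so $s=32$ and there is a single $\upsilon$. Then (7.1) and $0<u_0<1$ give $g_0=u_0=1/2$ on root classes. There are 16 of them, so they are all the nonsingular vectors of a Lagrangian subspace. They form an affine 4-space.

Over $\upsilon$ we have $\mu=\frac12+\frac18\sum_\xi\pm(-1)^{(v,r_\xi)}$. This takes values in $\{0,1\}$ exactly when the signs form a bent function. Bent functions in four variables exist and are quadratic [Rot76]. They form one orbit under affine substitutions and the addition of affine functions. These operations come from the stabilizer of the Lagrangian and from the $E(e,e')$. Conditions (7.2) hold, so we get exactly one more product. ∎

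## 8. The wild case: six products of type $4^6$

### 8.1. Connected components

Suppose $\dim X\ge4$. For $y\in L\setminus2L'$ with class $\bar y$, and for $\xi\in X$, put

$$A(\xi,y)=\operatorname*{mean}_{r\in\xi}\ \mu(r)\,i^{(r,y)},\qquad B(\xi,y)=\operatorname*{mean}_{z\in L}\ \mu(y+2z)(-1)^{(z,\xi)}.$$

The real part of (5.1) says that $\mu(y)-\mu(y+2e)$ is a fixed positive multiple of $\sum_{(r,e)\text{ odd}}\mu(r)i^{(r,y)}$. This involves $e$ only modulo $2L$, so it holds for all $y+2z$. Take its Fourier coefficients in $z$. We find that $z\mapsto\mu(y+2z)$ involves only characters from $X$, and that for some $\kappa>0$

$$A(\xi,y)=\kappa B(\xi,y)\qquad(\xi\ne0,\bar y).\tag{8.1}$$

**Proposition 8.1.** *Suppose $\Delta^0$ has an adjacent pair. Then the roots span an integral lattice. Each connected component of root classes with more than one element consists of the 15 nonzero vectors of a nondegenerate 4-space, so it is $A_5$ modulo 2. Roots over distinct orthogonal classes of such a component are orthogonal modulo 4.*

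*Proof.* Take a component $C$ and an isotropic $e\in L$ that pairs oddly with one of its roots. Apply Lemma 5.5, and choose $L$ to contain $J_0$. Then $\dim X\ge4$. Moreover $C$ has a root $r$, over some class $\xi$, for which $r+2e'$ is not a root for some $e'\in J_0\cap r^\perp$.

Let $P(\xi)$ be the union of the Fourier supports of $z\mapsto\mu(r+2z)$, over all roots $r$ above $\xi$. It is stable under adding $\xi$, and it lies in $\xi^\perp$ because $\mu$ is even. By the above it is larger than $\{0,\xi\}$. By (8.1), the relation $\xi'\in P(\xi)$ is symmetric for distinct nonzero classes. It holds exactly when $A(\xi,y)\ne0$ for some $y$ over $\xi'$.

Fix a root $t$ adjacent to $\xi$. Let $G$ be the group of $y\in L$ that pair evenly with $\xi$ and $t$, and for which $(r,y)\bmod4$ is the same for all roots $r$ over $\xi$. Let $\delta$ be the mean of $\mu$ on $\xi$. For $y$ pairing evenly with $\xi$ and $t$, (5.2) shows that $A(\xi,y)=\pm\delta$ if $y\in G$, and $A(\xi,y)=0$ otherwise.

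Therefore $P(\xi)=\bar G\oplus\langle\xi\rangle$, where $\bar G$ is the image of $G$ in $X$. By (8.1), each $y\in G$ with $\bar y\ne0$ is congruent to a root modulo $2L$, so $Q(y)$ is odd. Hence $\bar G$ is a line or a nondegenerate plane.

Suppose $\bar G=\langle\bar y\rangle$. For some root $r$ over $\xi$, the function $z\mapsto\mu(r+2z)$ is the indicator of a coset of index 4. So $|A(\xi+\bar y,r)|=\kappa/4$. The classes $\xi$ and $\xi+\bar y$ are conjugate under $W$, which gives $\delta\ge\kappa/4$.

Then $|B(\xi,y)|\ge1/4$. As $z\mapsto\mu(y+2z)$ is supported on a hyperplane, it must have Fourier support exactly $\langle\xi,\bar y\rangle$. But $\sigma_t$ preserves $y+2L$ and moves this plane, a contradiction.

So $\bar G$ is a plane. With $\xi$ and $\bar t$ it spans a nondegenerate 4-space $X_4$, all of whose nonzero vectors are root classes. By conjugation, $P(\xi')=\xi'^\perp\cap X_4$ for each of them. A root class outside $X_4\cup X_4^\perp$ would have a reflection that fixes some $\xi'$ and moves $P(\xi')$. So $C=X_4\setminus0$.

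Now let $y$ be a root over $\xi'\in C$. The roots in $y+2L$ have constant pairings with the group $G$ of $\xi'$. So they form exactly one coset of $2P(\xi')^\perp$, and $B(\xi,y)=1/8$ for $\xi\in P(\xi')$. By (8.1), $A(\xi,y)>0$. This gives $(r,y)\equiv0\bmod4$.

Let $G_0$ be the group of $z\in2L'$ with $(r,z)\bmod4$ constant on the roots over $\xi$. It is the same for all $\xi\in C$, by conjugation. Let $v\in\Delta^1$. If $v$ pairs evenly with all roots over $C$, then $2v\in G_0$. Otherwise $y$ and $\sigma_vy$ lie in the same group $G$ for some root $y$ with $(v,y)$ odd, and again $2v\in G_0$.

So for any root $y$ over $C$, some $y+2v+2z$ with $z\in L$ is a root. Pairing with $2v'\in G_0$ gives $(v,v')\in\mathbb Z$ for all $v,v'\in\Delta^1$.

Finally, orthogonality modulo 4 does not depend on $L$. So $\bar G\ne0$ for any other choice of $L$ with $\dim X\ge4$, and the argument applies there too. ∎

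Up to duality, the roots therefore lie in a unimodular lattice, which we identify with $I=2U\oplus\mathbb Z^6$. Take $L$ to be its even sublattice, and let $\mathbf c$ be a characteristic vector of $I$. Then $X=L/(2I+\mathbb Z\mathbf c)$ has dimension 8.

Each $\xi\in X$ has a unique lift modulo $2I$ with $Q$ odd; pairings with $\xi$ refer to this lift. There are 240 classes $v\in I/2I$ with $(v,v)\equiv1\bmod4$. The functions $q_v(\xi)=1+(v,\xi)$ identify the 120 pairs $\{v,v+\mathbf c\}$ with the quadratic forms on $X$ of Arf invariant 1.

In this lattice $G_0\supset2I$. So the roots over a component $A_5$ are exactly the vectors that satisfy the congruences of Proposition 8.1, and they have density $1/4$. They are determined by any sublattice $A_4$ spanned by roots. By Witt's theorem, such a component is conjugate to the one containing the vectors $\pm\epsilon_i\pm\epsilon_j$.

### 8.2. The linear conditions

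For $r_1=\epsilon_1+\epsilon_2$, $r_2=\epsilon_3+\epsilon_4$, $r_3=\epsilon_5+\epsilon_6$, consider the divisor equal to $i^{(r,r_{j+1})}$ on the vectors $r\equiv r_j\bmod2I$ with $Q=1$. Its translates give a divisor $d_P$, defined up to sign, for each totally isotropic plane $P\subset X$.

Let $\mathcal E$ be the space of functions $\varepsilon$ on the 240 classes with $\hat\varepsilon=32\varepsilon$ on $I/2I$. They are odd under $v\mapsto v+\mathbf c$.

For a Lagrangian $\Pi\subset X$, let $I_\Pi$ be its preimage in $L$, with the form $Q/2$. This lattice is isometric to $I$. Passing to it realizes the duality.

**Lemma 8.2.** *The elements of $\mathcal E$ and the divisors $d_P$ are principal of weight 0.*

*Proof.* For $\mathcal E$ this is Lemma 2.2 with $n=1$ and $M=I(2)$.

For $\Pi\supset P$, the divisor $d_P$ is a function $\pm1$ on 48 classes modulo $2I_\Pi$. In the sum $\sum d_P(r)d_P(r')i^{(r,r')}$, terms from different fibres are all 1, and terms within a fibre cancel. The sum is $6\cdot16^2=32\cdot48$. By Parseval's identity, $d_P$ lies in the space $\mathcal E$ of $I_\Pi$. ∎

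Let $g(\xi)$ be the proportion of roots over $\xi$, and put $S=\sum g(\xi)$.

**Proposition 8.3.** *On the vectors with $Q=1/2$ we have $\mu=(h+\varepsilon)/2$, where $\varepsilon\in\mathcal E$ and*

$$h(v)=1+\frac S3-\sum_{(v,\xi)\text{ odd}}g(\xi)\ \in\{0,1,2\}.\tag{8.2}$$

*On the vectors $r_\xi+2z$ with $Q=1$ we have*

$$\mu=g(\xi)+\delta_\xi(-1)^{(z,z)}+\sum_{P\ni\xi}c_Pd_P.\tag{8.3}$$

*Here $\delta_\xi=0$ if $h(v)>0$ for some $v$ with $(v,\xi)$ odd. Conversely, any divisor given by these formulas with all $\delta_\xi=0$ is principal of weight 3.*

*Proof.* Equation (8.3) is (8.1) written out. Indeed, if $(r_\xi,r_{\xi'})\equiv0\bmod4$, then $i^{(r,y)}=i^{(r,r_{\xi'})}i^{(r_\xi,y)}$ for $r$ over $\xi$ and $y$ over $\xi'$. A root $v$ with $(v,\xi)$ odd has a reflection that changes the parity of $z$, so it forces $\delta_\xi=0$.

On a pure plane, $\eta^6\varphi_{1/4}$ is a theta series, so it has no terms of radius $1/2$. Hence the roots in $\Delta^1$ have level at least $1/2$. As in Lemma 5.3, and using $v\mapsto-v$, they are defined modulo $2I$.

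The triples of mutually adjacent classes with sum zero span all functions on $X\setminus0$. This is because the Gram matrix of their incidence matrix has eigenvalues $192$ and $64\pm8$. So a combination of translates of $\Psi_3$, of weight $S$, has multiplicity $g$ on $Q=1$. On $Q=1/2$ its multiplicity is $\frac14\sum g(\xi)((-1)^{(v,\xi)}+\frac13)$.

Average $\mu$ over the kernel of reduction modulo 2, and subtract this combination. We obtain a principal divisor $\nu$ of weight $3-S$, supported on $Q=1/2$.

For $\nu$, the form $\eta^6\varphi_{1/2}$ is a theta series. The proofs of Lemma 5.4 and Proposition 6.1 apply modulo $2I$. They show that $\nu$ minus its mean lies in $\mathcal E$. By comparison with $\Psi_4$, the mean is $(3-S)/6$. This gives (8.2). The converse follows from the same forms and Lemma 8.2. ∎

### 8.3. The six solutions

A *plane* of roots is a totally isotropic plane $P$ over which $\mu=(1\pm d_P)/2$.

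**Theorem 8.4.** *There are exactly six products of type $4^6$, one for each column below. The components of $\Delta^0$ are mutually orthogonal and independent, and $h\in\{0,1\}$ is given by (8.2).*

| | (i) | (ii) | (iii) | (iv) | (v) | (vi) |
|---|---|---|---|---|---|---|
| $\Delta^0$ | empty | $P$ | $P+P'$ | $A_5$ | $A_5+P$ | $2A_5$ |
| $S$ | $0$ | $3/2$ | $3$ | $15/4$ | $21/4$ | $15/2$ |
| classes in $\Delta^1$ | 120 | 96 | 72 | 60 | 36 | 0 |

*Proof.* The isolated classes lie in a Lagrangian $\Pi$. By Proposition 8.1, a plane with $c_P\ne0$ through an isolated class consists of isolated classes. Choose an odd vector $z_0$ that pairs oddly with all of $\Pi$. Over an isolated class, translation by $2z_0$ changes the sign of every nonconstant term in (8.3). So $g\in\{0,\frac12,1\}$ there.

*No component $A_5$.* Put $n=2S$. Regard the points $\xi$, with multiplicities $2g(\xi)$, as the columns of a binary code of length $n$. The restrictions $\ell=q_v|_\Pi$ are the 15 nonzero linear forms, and (8.2) reads

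$$h(\ell)=1-n/3+\operatorname{wt}(\ell)/2 .$$

So $\sum h(\ell)=15-n$. This is the value of $n$ for the dual lattice $I_\Pi$, so we may assume $n\le7$. Integrality gives $n\in\{0,3,6\}$, and the columns sum to zero.

If $g(\xi)=1/2$, then $\sum_{\ell(\xi)=0}h(\ell)=5-n/3>0$. So $\delta_\xi=0$, and $\xi$ lies in a plane on which $g=1/2$. For $n=3$ this gives (ii).

For $n=6$, the condition $h\ge0$ shows that the columns span $\Pi$. So they are not all doubled, and they contain a plane. The other three columns form a complementary plane, which gives (iii).

*Some component $A_5$.* Two such components span $X$, and give (vi) with $h=0$.

If there is just one, the isolated classes lie in a plane $P\subset X_4^\perp$. Put $u=\sum_Pg$. Then

$$h(v)=\operatorname{Arf}(q_v|X_4)+u/3-\sum_{0\ne\xi\in P,\ q_v(\xi)=0}g(\xi).$$

When $q_v|P=0$ this equals $1-2u/3$, so $u=0$ or $3/2$. In the second case, the other values of $h$ force $g=1/2$ on $P$, and $\delta_\xi=0$. We obtain (iv) and (v).

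In all six cases $\Delta^0$ has the form (8.3) with $\delta_\xi=0$. For $A_5$ it is $\frac14(1+\sum\pm d_P)$, summed over the 15 totally isotropic planes of $X_4$. It remains to find the $\varepsilon\in\mathcal E$ with $|\varepsilon|=h$.

*The signs.* Write $I\otimes\mathbb Z_2=4U\oplus\langle-1\rangle^2$, and put $H=4U/2\cdot4U\cong X$. Choose the splitting so that the planes of roots are totally singular and $X_4$ has plus type. Then $\mathcal E$ becomes the space of functions on the 120 nonsingular vectors $w\in H$ with $\hat\varepsilon=-16\varepsilon$ on $H$.

On a 4-space of plus type, let $\varepsilon_0$ be $1$ on one copy of $A_2$ and $-1$ on the other. Up to scalars it is the only function supported on nonsingular vectors with $\hat\varepsilon_0=-4\varepsilon_0$.

The reflection in $\mathbf c$ replaces $\varepsilon$ by $-\varepsilon$. The transformations $E(e,2e')$ are trivial modulo $2I$, and they change the signs of the planes of roots independently. So we may normalize $\varepsilon$ first and those signs afterwards.

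*Cases (iv) and (v).* Invariance under the reflections of $A_5$ gives $\varepsilon=\varepsilon_1\otimes\varepsilon_0$. Here $\varepsilon_1$ is supported on the ten singular vectors of $X_4^\perp$ and satisfies $\hat\varepsilon_1=4\varepsilon_1$. So it is a combination of the indicators of the six totally singular planes. On the $3\times3$ grid of nonzero singular vectors it has the form $\alpha_i+\beta_j$, and $\varepsilon_1(0)=\sum\alpha_i+\sum\beta_j$.

In (iv) all values are $\pm1$. Up to symmetry this gives $\alpha=(1,1,-1)$ and $\beta=0$. In (v), $\varepsilon_1$ vanishes exactly on $P$, which gives $\alpha=(0,1,-1)$ and $\beta=0$. The symmetries used are induced by reflections orthogonal to the chosen $A_4$, so they preserve the component $A_5$.

*Cases (ii) and (iii).* Here $\varepsilon$ vanishes on $P^\perp$. By Fourier inversion, its sum over each coset of $P$ is zero. Put $H'=P^\perp/P$, and take coordinates on $H$ with $Q=u_1t_1+u_2t_2+Q(y)$, where $y\in H'$ and $P$ is the $t$-plane.

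On $u=(1,0)$ we then have $\varepsilon=(-1)^{t_2}b(y)$. The equation $\hat\varepsilon=-16\varepsilon$ has exactly one solution of this kind for each function $b$ on $H'$. Its values on the other two nonzero $u$ are

$$\pm\tfrac14\,\hat b\qquad\text{and}\qquad\pm\tfrac14\,\widehat{(-1)^Qb}.$$

In (ii), both $b$ and $(-1)^Qb$ must be bent, so they are quadratic. There are twelve possible alternating forms for $b$. Under $\mathrm{GL}_4(\mathbb F_2)\cong\mathfrak A_8$, nondegenerate alternating forms correspond to pairs of letters. If the form of $H'$ is $\{1,2\}$, the twelve are $\{1,j\}$ and $\{2,j\}$ with $j\ge3$.

The group $\mathrm O(H')=\mathfrak S_3\wr\mathfrak S_2$ is transitive on them, because its odd permutations of $\{3,\dots,8\}$ exchange 1 and 2. Eichler transformations along $P$ change $b$ by arbitrary affine functions. So there is exactly one solution.

In (iii), $b$ and its two transforms must vanish exactly on $P'\subset H'$. So on each of the three other cosets $y+P'$, the function $b$ is $\pm$ a nontrivial character different from $(y,\cdot)$. The three characters are distinct, so they form a derangement of three letters.

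The two derangements are conjugate under $\mathrm{GL}(P')$. The eight choices of signs are related by the $E(e,x)$ with $e\in P$, $x\in P'$, and by $\varepsilon\mapsto-\varepsilon$. Again there is exactly one solution.

*Case (i).* The roots span $I$, so any Leech plane is pure. Let $P$ be its image in $H$. The roots outside $P^\perp$ are leading, of level $1/2$. So $\varepsilon$ sums to zero on each coset of $P$ outside $P^\perp$.

The functions that vanish on $P^\perp$ and have this property are stable under the Fourier transform. Hence $\varepsilon$ is a solution of (ii), plus a solution supported on $P^\perp$. The latter is the pullback of $\pm\varepsilon_0$. The transformation $E(e_1,e_2)$ along $P$ changes the relative sign. So there is exactly one solution.

Proposition 8.3 gives existence in all six cases, and Lemma 5.2 gives uniqueness. The number $S$ measures the 2-adic volume of $\Delta^0$, and duality replaces it by $15/2-S$. So $S$ and the number of components $A_5$ distinguish the six products. ∎

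## 9. Proof of the main theorem and some questions

*Proof of Theorem 1.1.* By Propositions 3.2 and 3.3 and Theorem 4.1, every Leech plane has one of the 17 types.

If some plane is tame or has type $1^{-3}3^9$, then $F$ is the corresponding $\Phi_g$, by Theorems 4.1 and 6.3. These are twelve distinct products from [SWW23, SWW26].

None of the twelve has a plane of one of the other five types. Four of them are additive lifts [SWW23, Chapter 9], so their boundary values are Eisenstein series [Bor98, Theorem 14.3]. The other eight have a weight, a determinant or a ratio of root norms that Lemma 5.1 excludes.

For any other $F$, all Leech planes have the same type. Indeed, $2^36^3$ and $4^6$ have different determinants. The type $2^44^4$ has roots of norm ratio 2, which Lemma 5.1 excludes for $3^8$.

Theorems 6.2, 7.1 and 8.4 now give $1+1+2+2+6=12$ further products. Their sets of roots differ from those of the first twelve. The total is 24.

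Finally, each of the 17 types is a Frame shape of $\mathrm{Co}_0$. Each of $2^44^4$, $2^36^3$ and $4^6$ is the type of only one conjugacy class [Kon85]. So each type contains exactly one twisted denominator. ∎

**Remark 9.1.** In case (i) of Theorem 8.4, the signs $\varepsilon$ and $-\varepsilon$ give two equivalent products whose product is $\Psi_4$. So this form of weight 6 on $2U\oplus D_6$ factors into two forms of singular weight. For other splittings of reflective divisors modulo 2, see [FS05].

**Question 9.2.** Do the seven products that are not twisted denominators come from vertex algebras, for instance through twists by non-cyclic groups?

**Question 9.3.** What is the list for $3\le l\le6$? Proposition 3.1 remains valid in that range, but many more types occur. We have not classified them.
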